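\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Conjugacy of one-dimensional minimal systems]{Conjugacy of one-dimensional minimal systems is a complete orbit equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that conjugacy and flip conjugacy of minimal homeomorphisms of the product of the Cantor set and the circle are complete orbit equivalence relations. Dimension one is the least possible. The proof also shows that every Polish group is a quotient of a closed subgroup of the unitary group.
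\end{abstract}

\maketitle

\section{Introduction}

Classification problems are compared by Borel reducibility. An equivalence relation $E$ on a standard Borel space is \textbf{Borel reducible} to another one, $E'$, if some Borel map $f$ satisfies $x\,E\,y\Leftrightarrow f(x)\,E'\,f(y)$. An \textbf{orbit equivalence relation} is one induced by a Borel action of a Polish group. It is \textbf{complete} if all the others are Borel reducible to it. Homeomorphism of compact metric spaces is complete in this sense, by a theorem of Zielinski \cite{Zi}. A relation is \textbf{classifiable by countable structures} if it is Borel reducible to the orbit equivalence relation of an $S_\infty$-action. By Hjorth's theory of turbulence \cite{Hj}, a complete orbit equivalence relation is not.

For minimal systems the phase space matters. Conjugacy of homeomorphisms of the Cantor set is classifiable by countable structures \cite{CG}. Its restriction to minimal homeomorphisms is not Borel \cite{DGKKK}, and is as complex as isomorphism of countable graphs \cite{D1}. Li and Peng \cite{LP} proved that for general minimal compact systems none of conjugacy, flip conjugacy and pointed conjugacy is classifiable by countable structures. The pointed relation is Borel, and they determined its degree. For the unpointed relation they recorded Sabok's conjecture that it is a complete orbit equivalence relation.

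Dai, Deng, Shi, Wu and Yang \cite{D2} have recently proved this conjecture. Their systems are infinite-dimensional, since they contain Hilbert cubes. Moreover, two of them are conjugate exactly when their phase spaces are homeomorphic, so the complexity comes from varying the space. Vejnar asked whether the complexity of minimal systems can be realized on one concrete space (see \cite[Section 1]{Pe}). The best result in this direction that we know is due to Peng \cite{Pe}: conjugacy of minimal homeomorphisms of the two-torus is not classifiable by countable structures.

We show that the maximal complexity is attained on a single space of dimension one. Let $\T=\mathbb{R}/\Z$.

\begin{theorem}\label{main}
The conjugacy relation of minimal homeomorphisms of $2^\N\times\T$ is a complete orbit equivalence relation. The reduction can be chosen so that its values are strictly ergodic skew products
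$$(\omega,u)\mapsto(S\omega,\,u+\varphi(\omega)),$$
all isomorphic to each other as measure-preserving systems.
\end{theorem}

\begin{theorem}\label{flip}
The flip conjugacy relation of minimal homeomorphisms of $2^\N\times\T$ is a complete orbit equivalence relation.
\end{theorem}

The dimension is optimal. A zero-dimensional minimal system is finite or lives on the Cantor set, so such systems are classifiable by countable structures.

The main new ingredient concerns Polish groups. We construct one group of automorphisms of a sequence of trees which maps onto every Polish group. This has a consequence outside dynamics.

\begin{theorem}\label{unitary}
Every Polish group is a topological quotient of a closed subgroup of the unitary group $U(\ell^2)$ with the strong operator topology. Consequently, $U(\ell^2)$ induces a complete orbit equivalence relation.
\end{theorem}

This answers a question of Kechris, for which Gao and Pestov \cite{GP} settled the abelian case. Ding, Li and Peng \cite{DLP} showed that a non-universal Polish group can induce a complete orbit equivalence relation. Hevessy and Vejnar \cite{HV} found such a group with a faithful unitary representation.

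Several ideas are borrowed. Topologizing a free group so that conjugation by each letter has a prescribed modulus goes back to Ding and Gao \cite{DG}; see also \cite{Di,Ga2}. Our trees are built by Stallings folds \cite{St}. From \cite{D2} we take the idea of letting a product of finite symmetric groups commute with a minimal system, and of passing to the closure of the graph of a discontinuous observable. Information is stored in singular fibres over an odometer as in \cite{LP}, and it is recovered from asymptotic pairs as in \cite{Pe}.

The trees are constructed in Section \ref{s:trees}. In Section \ref{s:lift} we lift Polish groups to them. This presents a complete orbit equivalence relation as isomorphism of countable structures, subject to a bound on how far the roots of the trees are moved. In Section \ref{s:systems} we code the structure by a Cantor minimal system and the bound by a circle-valued cocycle. Section \ref{s:iso} determines when the resulting systems are conjugate and proves Theorems \ref{main} and \ref{flip}. Theorem \ref{unitary} is proved in Section \ref{s:unitary}.

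\section{Preliminaries}

A \textbf{system} is a compact metrizable space with a homeomorphism. Two systems $(X,f)$ and $(Y,g)$ are \textbf{conjugate} if $hf=gh$ for some homeomorphism $h\colon X\to Y$. They are \textbf{flip conjugate} if $f$ is conjugate to $g$ or to $g^{-1}$. A system is \textbf{strictly ergodic} if it has exactly one invariant probability measure and this measure has full support. Such a system is minimal. Two points $p,q$ are \textbf{forward asymptotic} if the distance between $f^mp$ and $f^mq$ tends to $0$ as $m\to+\infty$, and \textbf{asymptotic} if it does so as $|m|\to\infty$.

For a compact metrizable space $X$, the minimal homeomorphisms form a $G_\delta$ subset of the Polish group $\Homeo(X)$. Conjugacy and flip conjugacy on this set are induced by continuous actions of $\Homeo(X)$ and $\Homeo(X)\times\Z/2\Z$. So only the lower bounds in Theorems \ref{main} and \ref{flip} need proof.

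We use three known facts. For the first, see \cite[Chapter 2]{Ga}.

\begin{fact}\label{polish}
Let $G$ be a Polish group. If $g_n^{-1}g_m\to1$ and $g_ng_m^{-1}\to1$ as $n,m\to\infty$, then $(g_n)$ converges. Hence a continuous homomorphism into $G$ from a dense subgroup of a Polish group extends continuously to the whole group. A continuous homomorphism of a Polish group onto $G$ is open.
\end{fact}

The second follows from Zielinski's theorem \cite{Zi} and the extension theorem for homeomorphisms between $Z$-sets \cite{vM}.

\begin{fact}\label{cube}
Let $Q$ be the Hilbert cube. The action of $\Homeo(Q)$ on the nonempty closed subsets of $Q$ induces a complete orbit equivalence relation.
\end{fact}

The third is proved by a back-and-forth argument; see \cite{Pel} or \cite[Proposition 1]{Zi}.

\begin{fact}\label{isolated}
Let $X$ and $X'$ be infinite compact metric spaces in which the isolated points are dense. Every homeomorphism between their sets of non-isolated points extends to a homeomorphism $X\to X'$.
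\end{fact}

\section{A tower of trees}\label{s:trees}

Let $F$ be the free group on letters $s_{k,l}$, where $k,l\in\N$. We say that $s_{k,l}^{\pm1}$ has \textbf{level} $k$. Put
$$L_k=\{s_{k,l}:l\in\N\},\qquad I_k=\{s_{i,l}^{\pm1}: i,l<k\}.$$
Note that $I_k$ is finite. Let $F_n$ be the subgroup generated by the letters of level less than $n$, and let $r_n\colon F\to F_n$ be the retraction that deletes all other letters.

Call a sequence $(H_k)_{k\in\N}$ of subgroups of $F$ \textbf{admissible} if for all $k$
\begin{equation}\label{adm}
L_k\ \cup\ H_{k+1}\ \cup\ \bigcup_{e\in I_k}e^{-1}H_{k+1}e\ \subseteq\ H_k .
\end{equation}
Termwise intersections of admissible sequences are admissible. From now on $(H_k)$ denotes the smallest admissible sequence. The subgroups generated by the left-hand sides of \eqref{adm} form an admissible sequence too, so $H_k$ is generated by the left-hand side of \eqref{adm}.

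\begin{lemma}\label{basic}
For all $n,k\in\N$ and $w\in F$:
\begin{enumerate}
\item $H_n\subseteq\ker r_n$;
\item $r_n(H_k)\subseteq H_k$;
\item $wH_mw^{-1}\subseteq H_k$ for all large $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sequences $(\ker r_k)_k$ and $(r_n^{-1}(H_k))_k$ are admissible, which gives (1) and (2). If $w$ is a letter or its inverse, then $w^{-1}\in I_{m-1}$ for large $m$, and (3) follows from \eqref{adm}. The general case follows by induction on the length of $w$.
\end{proof}

\begin{definition}
Let $T_k$ be the simple graph with vertex set $F/H_k$ in which $gH_k$ is joined to $gsH_k$ for every $g\in F$ and every letter $s$ of level less than $k$. Its \textbf{root} is $o_k=H_k$. The \textbf{label} of an oriented edge $(gH_k,g'H_k)$ is $r_k(g)^{-1}r_k(g')$. We write $d_k$ for the path metric and $|w|_k=d_k(o_k,wo_k)$.
\end{definition}

By Lemma \ref{basic}(1), labels are well defined and there are no loops. The group $F$ acts on $T_k$ by automorphisms preserving labels. The natural map $T_{k+1}\to T_k$ collapses the edges with labels of level $k$ and sends every other edge to an edge with the same label.

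\begin{lemma}\label{tree}
Each $T_k$ is a tree. If $k\geq1$, every vertex has countably infinite degree.
\end{lemma}

\begin{proof}
If we identify two vertices of a tree at distance at most $2$, and discard loops and repeated edges, we get a tree: we have contracted an edge or folded two adjacent edges. Identifications do not increase distances, so the same holds for finitely many pairs at distance at most $2$. It then holds for any set of such pairs, since a cycle in the quotient would appear after finitely many identifications.

For $k\leq n$, let $T_{k,n}$ be the subgraph of $T_k$ formed by the vertices $gH_k$ and the edges $\{gH_k,gsH_k\}$ with $g\in F_n$. Since $H_n\cap F_n$ is trivial, $T_{n,n}$ is the Cayley tree of $F_n$. Let $k<n$. By Lemma \ref{basic}(2), $H_k\cap F_n=r_n(H_k)$. This group is therefore generated by $L_k$, by $H_{k+1}\cap F_n$, and by the elements $e^{-1}ue$ with $e\in I_k$ and $u\in H_{k+1}\cap F_n$. If $h$ is one of these generators and $g\in F_n$, then $gH_{k+1}$ and $ghH_{k+1}$ are at distance at most $2$ in $T_{k+1,n}$. For $h=e^{-1}ue$, both are adjacent to $ge^{-1}H_{k+1}$. Thus $T_{k,n}$ is obtained from $T_{k+1,n}$ by identifying pairs at distance at most $2$.

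By descending induction on $k$, each $T_{k,n}$ is a tree. So is their increasing union $T_k$. Finally, if $k\geq 1$, the vertices $gsH_k$ with $s\in L_0$ are distinct neighbours of $gH_k$.
\end{proof}

The next lemma is the key point. An element of $H_k$ is a product of the generators in \eqref{adm}, and the tree $T_{k+1}$ counts how many are needed.

\begin{lemma}\label{factor}
Let $w\in H_k\cap F_n$, where $k<n$. Then $w$ is a product of at most $2|w|_{k+1}+1$ factors, each of the form $t^{\pm1}$, $u$ or $e^{-1}ue$, where $t\in L_k$, $e\in I_k$, $u\in H_{k+1}\cap F_n$, and $|u|_j\leq|w|_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_m$ be the labels along the geodesic from $o_{k+1}$ to $wo_{k+1}$, so that $m=|w|_{k+1}$. We first show that
\begin{equation}\label{cut}
w=u_0e_1u_1\cdots e_mu_m,\qquad u_i\in H_{k+1}\cap F_n,\qquad |u_i|_j\leq|w|_j\ \text{ for all }j.
\end{equation}
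Write $w$ as a reduced word, with prefixes $1=w_0,w_1,\dots,w_p=w$. For each $j>k$ we choose a set $J_j\subseteq\{1,\dots,p\}$ such that the edges $(w_{i-1}o_j,w_io_j)$ with $i\in J_j$, taken in order, form the geodesic from $o_j$ to $wo_j$.

For $j\geq n$ take $J_j=\{1,\dots,p\}$. This walk does not backtrack, because its labels form a reduced word. Suppose $J_{j+1}$ is chosen. The corresponding geodesic projects to a walk from $o_j$ to $wo_j$ in the tree $T_j$, possibly with pauses. This walk traverses every edge of the geodesic in $T_j$, and the first traversals occur in the right order and direction. Let $J_j\subseteq J_{j+1}$ be the set of their positions.

Now cut the word $w$ at the positions in $J_{k+1}$. The letters in these positions are $e_1,\dots,e_m$, and the subwords $u_i$ between them lie in $H_{k+1}$. Each $u_i$ has the form $w_q^{-1}w_{q'}$, where for every $j>k$ both $w_qo_j$ and $w_{q'}o_j$ lie on the geodesic from $o_j$ to $wo_j$. Hence $|u_i|_j\leq|w|_j$ for $j>k$. For $j\leq k$ we have $|u_i|_j=0$. This proves \eqref{cut}.

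By a \textbf{move} in $T_{k+1}$ we mean either one edge with a label of level $k$, or a walk of two edges with labels $e^{-1},e$ for some $e\in I_k$. Since $H_k$ is generated by the left-hand side of \eqref{adm}, some concatenation of moves leads from $o_{k+1}$ to $wo_{k+1}$. Take one with the fewest edges. It does not backtrack inside a move, since that move could be deleted. Suppose it backtracks between two consecutive moves. The two labels involved are mutually inverse, and $I_k$ contains nothing of level $k$, so the moves are of the same kind. If they are single edges, both can be deleted. Otherwise their labels are $e^{-1},e,e^{-1},e$, and deleting the two middle edges leaves one move. Both cases contradict minimality.

So the geodesic is a concatenation of moves. That is, the sequence $e_1,\dots,e_m$ splits into single terms of level $k$ and consecutive pairs $e^{-1},e$ with $e\in I_k$. Grouping \eqref{cut} accordingly proves the lemma.
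\end{proof}

Let $C$ be the disjoint union of the vertex sets of the trees $T_k$ for $k\geq1$. By Lemma \ref{basic}(1), $F$ acts faithfully on $C$. Let $A$ be the closure of $F$ in the Polish group $\Sym(C)$. It acts on each $T_k$ by automorphisms. For $a\in A$ put $|a|_k=d_k(o_k,ao_k)$. Then $|ab|_k\leq|a|_k+|b|_k$ and $|a^{-1}|_k=|a|_k$.

The stabilizer $A_k$ of $o_k$ in $A$ is the closure of $H_k$. By Lemma \ref{basic}(3), the stabilizer of any point of $C$ contains some $A_m$. Hence the groups $A_k$ form a neighbourhood basis at the identity. Since $r_n(w)$ depends only on $wo_n$, the map $r_n$ extends to a continuous homomorphism from $A$ to the discrete group $F_n$, and $r_n(A_k)\subseteq H_k$.

\begin{lemma}\label{retract}
For $a\in A$ we have $r_n(a)\to a$, and $|r_n(a)|_k\leq|a|_k$ for all $n$ and $k$.
\end{lemma}

\begin{proof}
Given $k$, choose $w\in F$ with $a\in wA_k$. For large $n$ we have $r_n(w)=w$, so $r_n(a)\in wH_k\subseteq aA_k$. This gives the convergence. The map $gH_k\mapsto r_n(g)H_k$ is well defined, fixes $o_k$ and does not increase distances in $T_k$. This gives the inequality on $F$, and it passes to $A$ by continuity.
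\end{proof}

\section{Lifting Polish groups to the tower}\label{s:lift}

Consider the following subgroup of $A$, which contains $F$:
$$B=\{a\in A:\ \sup\nolimits_k2^{-k}|a|_k<\infty\}.$$

\begin{theorem}\label{lift}
Let $G$ be a Polish group and let $(O_k)_{k\geq1}$ be a sequence of open subgroups of $G$. There is a homomorphism $\pi\colon B\to G$ with the following properties.
\begin{enumerate}
\item Every element of $G$ is $\pi(a)$ for some $a$ such that $|a|_k\leq k$ for all $k$.
\item $\pi(B\cap A_k)\subseteq O_k$ for all $k\geq 1$.
\item For every neighbourhood $N$ of $1$ in $G$ there is $k$ such that $\pi(a)\in N$ whenever $a\in B\cap A_k$ and $|a|_j\leq3^j$ for all $j>k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a decreasing basis $(N_k)_{k\geq 1}$ of closed neighbourhoods of $1$. We choose open subgroups $G_k$, symmetric open neighbourhoods $V_k,W_k$ of $1$, and the values of $\pi$ on $L_k$, by recursion on $k$. Put $G_0=V_0=W_0=G$, and let $\pi(L_0)$ be dense in $G$. At step $k+1$, the map $\pi$ is already defined on the finite set $I_k$. So we can make the choices in such a way that:
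\begin{itemize}
\item $G_{k+1}\subseteq O_{k+1}$, and $\pi(e)^{-1}G_{k+1}\pi(e)\subseteq G_k$ for $e\in I_k\cup\{1\}$;
\item $V_{k+1}\subseteq N_{k+1}\cap G_{k+1}$, and $\pi(e)^{-1}V_{k+1}\pi(e)\subseteq W_k$ for $e\in I_k\cup\{1\}$;
\item every product of at most $2\cdot3^{k+2}+1$ elements of $W_{k+1}$ lies in $V_{k+1}$;
\item $\pi(L_{k+1})$ is a dense subset of $W_{k+1}$.
\end{itemize}
This defines a homomorphism $\pi\colon F\to G$. The sequence $(\pi^{-1}(G_k))_k$ is admissible, so $\pi(H_k)\subseteq G_k$.

\begin{claim}\label{small}
If $w\in H_k$ and $|w|_j\leq3^j$ for all $j>k$, then $\pi(w)\in V_k$.
\end{claim}

Fix $n$. We prove the claim for $w\in F_n$ by descending induction on $k$. For $k\geq n$ we have $w=1$. For $k<n$, Lemma \ref{factor} writes $w$ as a product of at most $2\cdot3^{k+1}+1$ factors. Each element $u$ occurring there has $\pi(u)\in V_{k+1}$, by the induction hypothesis. So $\pi$ maps every factor into $W_k$, and $\pi(w)\in V_k$. This proves the claim.

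Let $a\in B$, and let $k$ be so large that $2|a|_j\leq3^j$ for all $j>k$. By Lemma \ref{retract}, Claim \ref{small} applies to $r_n(a)^{-1}r_m(a)$ and to $r_n(a)r_m(a)^{-1}$ for all large $n$ and $m$. By Fact \ref{polish}, the limit
$$\pi(a)=\lim_n\pi(r_n(a))$$
exists. This extends $\pi$ to $B$, and the extension is a homomorphism because each $r_n$ is. If $a\in B\cap A_k$, then $r_n(a)\in H_k$ for all $n$. As $G_k$ is closed, this gives (2). If moreover $|a|_j\leq3^j$ for $j>k$, then $\pi(a)\in N_k$ by Lemma \ref{retract} and Claim \ref{small}. This gives (3).

To prove (1), fix $g\in G$. We construct levels $0=k_0<k'_0<k_1<k'_1<\cdots$ and letters $t_i\in L_{k_i}$, $t'_i\in L_{k'_i}$ such that the words $w_i=t_0\cdots t_{i-1}$ and $w'_i=t'_0\cdots t'_{i-1}$ satisfy
\begin{equation}\label{bf}
\pi(w_i)^{-1}g\,\pi(w'_i)\in W_{k_i},\qquad w_iH_{k_i}w_i^{-1}\subseteq H_i,\qquad w'_iH_{k'_i}(w'_i)^{-1}\subseteq H_i.
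\end{equation}
We start with $w_0=w'_0=1$. Suppose $w_i$, $w'_i$ and $k_i$ satisfy the first two conditions. By Lemma \ref{basic}(3), choose $k'_i>k_i$ satisfying the third. Since $\pi(L_{k_i})$ is dense in $W_{k_i}$, we can choose $t_i$ with $\pi(w_{i+1})^{-1}g\pi(w'_i)\in W_{k'_i}$. Next choose $k_{i+1}>k'_i$ satisfying the second condition for $w_{i+1}$. Finally, since $\pi(L_{k'_i})$ is dense in the symmetric set $W_{k'_i}$, we can choose $t'_i$ so that the first condition holds for $i+1$.

For $m\geq i$, both $w_i^{-1}w_m$ and $w_mw_i^{-1}$ lie in $H_i$. So $(w_i)$ converges to some $b\in A$. Likewise $(w'_i)$ converges to some $b'\in A$. A letter of level at least $k$ fixes $o_k$, and any other letter moves it by distance $1$. All the levels used are distinct, so $|b|_k+|b'|_k\leq k$. In particular $b,b'\in B$.

We have $r_{k_i}(b)=w_i$ and $r_{k'_i}(b')=w'_i$. So passing to the limit in \eqref{bf} gives $\pi(b)^{-1}g\pi(b')=1$. The element $a=b(b')^{-1}$ is as required.
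\end{proof}

We apply the theorem to a suitable action.

\begin{lemma}\label{source}
There is a continuous action of a Polish group $G$ on a countable discrete set $D$ such that the induced action on $2^D$ gives a complete orbit equivalence relation.
\end{lemma}

\begin{proof}
For $n\geq1$ let $Q_n$ be a finite $\frac1n$-dense subset of $Q$. Identify $Q$ with $Q\times\{0\}$, and put
$$D=\bigcup_{n\geq1}Q_n\times\{\tfrac1{2n},\tfrac1{2n+1}\}\subseteq Q\times[0,1],\qquad G=\Homeo(Q\cup D).$$
Then $D$ is the set of isolated points of the compact space $Q\cup D$, so $G$ acts continuously on $D$. For a nonempty closed set $Z\subseteq Q$, let
$$x_Z=\{(q,\tfrac1{2n}):\ n\geq1,\ q\in Q_n,\ \operatorname{dist}(q,Z)\leq\tfrac1n\}.$$
The map $Z\mapsto x_Z$ is Borel. The set of accumulation points of $x_Z$ is $Z$, and that of $D\setminus x_Z$ is $Q$.

If $g\in G$ and $gx_Z=x_{Z'}$, then $g|_Q$ maps $Z$ onto $Z'$. Conversely, let $h\in\Homeo(Q)$ map $Z$ onto $Z'$. By Fact \ref{isolated}, $h|_Z$ extends to a homeomorphism $Z\cup x_Z\to Z'\cup x_{Z'}$, and $h$ extends to a homeomorphism $Q\cup(D\setminus x_Z)\to Q\cup(D\setminus x_{Z'})$. Their union is an element of $G$ taking $x_Z$ to $x_{Z'}$. Now apply Fact \ref{cube}.
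\end{proof}

Fix such $G$ and $D=\{\delta_1,\delta_2,\dots\}$, and let $E$ be the orbit equivalence relation on $2^D$. Let $\pi$ be given by Theorem \ref{lift}, with $O_k$ the stabilizer of $\delta_k$. For $x\subseteq D$ and $k\geq 1$ put
$$R_k(x)=\{wH_k:\ w\in F,\ \pi(w)\delta_k\in x\}\subseteq T_k.$$
By Theorem \ref{lift}(2), the condition on $w$ depends only on the coset $wH_k$.

\begin{proposition}\label{normal}
For $x,x'\in2^D$ the following are equivalent.
\begin{enumerate}
\item $x\,E\,x'$.
\item There is $a\in A$ such that $aR_k(x)=R_k(x')$ and $|a|_k\leq k$ for all $k$.
\item There is $a\in A$ such that $aR_k(x)=R_k(x')$ for all $k$, and $|a|_k<2^k$ for all large $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a\in B$ and $w,w'\in F$ satisfy $awo_k=w'o_k$. Then $(w')^{-1}aw\in B\cap A_k$, so $\pi(w')\delta_k=\pi(a)\pi(w)\delta_k$. Hence $aR_k(x)=R_k(\pi(a)x)$ for all $a\in B$. So (1)$\Rightarrow$(2) follows from Theorem \ref{lift}(1). The implication (2)$\Rightarrow$(3) is trivial.

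In (3) we have $a\in B$, so $R_k(\pi(a)x)=R_k(x')$ for all $k$. A subset of $D$ contains $\delta_k$ exactly when its $R_k$ contains $o_k$. Therefore $\pi(a)x=x'$.
\end{proof}

\section{Circle extensions of Cantor systems}\label{s:systems}

We now associate a system to each $x\in2^D$. All choices in this section are independent of $x$.

\subsection{Finite approximations}
A \textbf{ball} of $T_k$ is a set $\beta(q,r)=\{c\in T_k:d_k(c,q)\leq r\}$ with $q\in T_k$ and $r\in\N$. Define $P_k\colon C\to[0,1]$ by
$$P_k(c)=\max\{0,\,1-2^{-k}d_k(c,o_k)\}\ \text{ for }c\in T_k,\qquad P_k(c)=0\ \text{ for }c\notin T_k.$$
By Lemma \ref{tree}, for $k\geq1$ we can write $T_k$ as an increasing union of subtrees $U_{k,n}$ containing $o_k$, where $U_{k,n}$ is regular of degree $n+2$. Let
$$C_n=\bigcup_{1\leq k\leq n}U_{k,n}\cap\beta(o_k,n),\qquad K=\prod_{n\in\N}\Sym(C_n).$$
The finite sets $C_n$ increase to $C$, and $K$ is a compact zero-dimensional group. Elements of $\Sym(C_n)$ act as the identity outside $C_n$.

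\begin{lemma}\label{finite}
For every $a\in A$ there is $\gamma=(\gamma_n)\in K$ such that:
\begin{enumerate}
\item for every ball $\beta$ of any $T_k$, we have $\gamma_n(\beta\cap C_n)=a\beta\cap C_n$ for all large $n$;
\item $|P_k(\gamma_nc)-P_k(c)|\leq2^{-k}|a|_k$ for all $k$, $n$ and $c\in C$.
\end{enumerate}
In particular, for every $c\in C$ we have $\gamma_nc=ac$ for all large $n$.
\end{lemma}

\begin{proof}
We define $\gamma_n$ on each set $T_k\cap C_n$ separately, so fix $k$. Let $(\Sigma_m)$ be an increasing sequence of finite subtrees containing $o_k$ with union $T_k$. Say that $n$ is $m$-good if some permutation of $T_k\cap C_n$ maps $\beta\cap C_n$ onto $a\beta\cap C_n$ for every ball $\beta=\beta(q,r)$ with $q\in\Sigma_m$ and $r\leq m$.

For each $m$, all large $n$ are $m$-good. Indeed, let $n\geq k$ be so large that $\Sigma_m\cup a\Sigma_m\subseteq U_{k,n}\cap\beta(o_k,n-m)$. Since $U_{k,n}$ is regular, $a|_{\Sigma_m}$ extends to an automorphism $a'$ of $U_{k,n}$. For each ball $\beta$ as above, $a'$ maps $\beta\cap C_n=\beta\cap U_{k,n}$ onto $a\beta\cap U_{k,n}=a\beta\cap C_n$. Restrict $a'$ to the union of the sets $\beta\cap C_n$, and extend it to a permutation of $T_k\cap C_n$.

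If $n$ is $m$-good for some $m$ with $2^k\leq m\leq n$, take the largest such $m$ and let $\gamma_n$ act on $T_k\cap C_n$ by a witnessing permutation. Otherwise let it act there as the identity. Then (1) holds. In the first case,
$$P_k(c)=\max\{0,\,1-2^{-k}d_k(\gamma_nc,ao_k)\}\qquad(c\in T_k\cap C_n),$$
and (2) follows from the triangle inequality. In all other cases the left-hand side of (2) is zero. The last assertion is (1) for balls of radius $0$.
\end{proof}

\subsection{Observables}
Write $C^{(r)}$ for the set of injective $r$-tuples from $C$. Let $(R^x_j)_{j\in J'}$ be the countable list of relations consisting of the set $C$, all the $F$-orbits in $C^{(r)}$ for all $r\geq1$, and the sets $R_k(x)$ for $k\geq1$. Only the last ones depend on $x$. Let $J$ be the disjoint union of $\{1,2,\dots\}$ and $J'$. To each $j\in J$ we attach an arity $r(j)$, a Cantor space $Y_j$ and a map $\theta^x_j\colon C^{(r(j))}\to Y_j$.
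\begin{itemize}
\item If $j=k$ is a positive integer, then $r(k)=1$, the space $Y_k$ consists of all $\{0,1\}$-valued functions on the set of balls of $T_k$, and $\theta^x_k(c)(\beta)=1$ exactly when $c\in\beta$.
\item If $j\in J'$, then $r(j)$ is the arity of $R^x_j$, the space $Y_j$ is $\{0,1\}^{C^{(r(j))}}$, and $\theta^x_j(t)$ is the indicator function of $\{t\}\cap R^x_j$.
\end{itemize}
Let $Y^x_j$ be the closure of the range of $\theta^x_j$, and fix a tuple $t_j\in C^{(r(j))}$.

Let $\Z_2$ be the group of $2$-adic integers, with valuation $\nu$. Choose points $\zeta_j\in\Z_2$ for $j\in J$ which, together with $1$, are linearly independent over $\Z$. Put
$$Z^\circ=\Z_2\setminus\Big(\Z\cup\bigcup_{j\in J}(\zeta_j+\Z)\Big),\qquad X=Z^\circ\times K.$$
The $j$th \textbf{observable} is the locally constant function on $(\Z_2\setminus\{\zeta_j\})\times K$ given by
$$h^x_j(z,\kappa)=\theta^x_j(\kappa_nt_j),\qquad\text{where }n=\nu(z-\zeta_j).$$

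\subsection{A Morse extension of the odometer}
We use a noncommutative version of Keane's generalized Morse sequences \cite{Ke}. Choose a sequence $(g_i)_{i\in \N}$ in $K$ with the following property: for each finite quotient $\Gamma=\prod_{n<N}\Sym(C_n)$, there are infinitely many disjoint blocks of $|\Gamma|$ consecutive terms whose images enumerate $\Gamma$. For $z\neq-1$ put
$$\lambda(z)=(g_{i-1}\cdots g_0)^{-1}g_i,\qquad\text{where }i=\nu(z+1).$$
Define a homeomorphism of $X$ by $S_0(z,\kappa)=(z+1,\kappa\lambda(z))$. It commutes with every left translation $\Lambda_\gamma(z,\kappa)=(z,\gamma\kappa)$. It preserves the product $\mu$ of the Haar measures.

\begin{lemma}\label{morse}
Every $S_0$-orbit is dense in $X$, and $\mu$ is the only $S_0$-invariant Borel probability measure.
\end{lemma}

\begin{proof}
Let $\varepsilon_0,\varepsilon_1,\dots$ be independent fair bits, and let $\Gamma$ be as above. For each $l$, the law of $g_{M-1}^{\varepsilon_{M-1}}\cdots g_l^{\varepsilon_l}$ in $\Gamma$ tends to the uniform law as $M\to\infty$. Indeed, the random product over one of the chosen blocks takes every value with probability at least $2^{-|\Gamma|}$. So each such block multiplies the total variation distance to the uniform law by at most $1-2^{-|\Gamma|}$, and the other terms do not increase it.

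If $z\equiv0\pmod{2^M}$ and $m=\sum_{i<M}m_i2^i$ with $m_i\in\{0,1\}$, then induction on $m$ gives
$$S_0^m(z,\kappa)=(z+m,\ \kappa\, g_{M-1}^{m_{M-1}}\cdots g_0^{m_0}).$$
Let $U\subseteq X$ be the set obtained by prescribing $z$ modulo $2^l$ and the image of $\kappa$ in $\Gamma$. By the first paragraph, the proportion of these $2^M$ points that lie in $U$ tends to $\mu(U)$, uniformly in the starting point. Apart from an initial segment, every forward orbit is a concatenation of such strings of length $2^M$. So every orbit visits $U$ with frequency $\mu(U)$, and both assertions follow.
\end{proof}

\subsection{The Cantor systems}
Let
$$\Omega=\Z_2\times\Big(K\times\prod_{j\in J}Y_j\Big)^{\Z},$$
a compact zero-dimensional space. Let $S$ be the homeomorphism of $\Omega$ that adds $1$ to the first coordinate and shifts the second. Write $z(\omega)$ for the first coordinate of $\omega$, and $\kappa(\omega)$, $y_j(\omega)$ for its coordinates at time $0$. Define $\iota_x\colon X\to\Omega$ by requiring $\iota_xS_0=S\iota_x$ and, for $\xi=(z,\kappa)$,
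$$z(\iota_x\xi)=z,\qquad\kappa(\iota_x\xi)=\kappa,\qquad y_j(\iota_x\xi)=h^x_j(\xi).$$
This is a topological embedding. Let $\Omega_x$ be the closure of its range. It is a Cantor set, since $X$ has no isolated points. The \textbf{singular fibres} are the sets
$$\Omega_x(j,\kappa)=\{\omega\in\Omega_x:\ z(\omega)=\zeta_j,\ \kappa(\omega)=\kappa\}.$$

\begin{lemma}\label{fibres}
\begin{enumerate}
\item $\iota_x(X)=\{\omega\in\Omega_x:z(\omega)\in Z^\circ\}$. No two distinct points of this set are asymptotic.
\item Two points of $\Omega_x(j,\kappa)$ differ at most in the coordinate $y_j$ at time $0$. In particular, they are asymptotic.
\item $y_j$ maps $\Omega_x(j,\kappa)$ homeomorphically onto $Y^x_j$.
\item Suppose $\xi_n\in X$, $\xi_n\to(\zeta_j,\kappa)$ and $h^x_j(\xi_n)\to y$. Then $\iota_x\xi_n$ converges to the point of $\Omega_x(j,\kappa)$ with $y_j=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
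The formula for $S_0^m$ defines a continuous map on $(\Z_2\setminus\Z)\times K$. The function $h^x_i\circ S_0^m$ is continuous on this set except where $z+m=\zeta_i$. If $z\in Z^\circ$, there is no exceptional pair $(i,m)$. If $z=\zeta_j$, the only one is $(j,0)$. This proves the first part of (1), as well as (2) and (4).

Asymptotic points have the same $z$-coordinate. For $\omega=\iota_x(z,\kappa)$ and $\omega'=\iota_x(z,\kappa')$, the element $\kappa(S^m\omega)\kappa(S^m\omega')^{-1}$ does not depend on $m$. This proves the rest of (1).

For (3), let $t\in C^{(r(j))}$. For large $n$, choose $\xi_n=(z^n,\kappa^n)\in X$ such that
\begin{equation}\label{approach}
\nu(z^n-\zeta_j)=n,\qquad\kappa^n_nt_j=t,\qquad\kappa^n_i=\kappa_i\ \text{ for }i\neq n.
\end{equation}
By (4), $y_j$ takes the value $\theta^x_j(t)$ on $\Omega_x(j,\kappa)$. Now use (2) and compactness.
\end{proof}

\subsection{The cocycle}
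For $k\geq1$ define continuous functions $p_k,v_k,\psi_k\colon\Omega\to[0,1]$ as follows. Let
$$p_k(\omega)=2^{-k}\sum_{0\leq r<2^k}y_k(\omega)(\beta(o_k,r)).$$
Thus $p_k(\omega)=P_k(c)$ whenever $y_k(\omega)=\theta^x_k(c)$. Let $v_k(\omega)=p_k(\omega)$ if $z(\omega)\equiv\zeta_k\pmod{2^{k+1}}$, and $v_k(\omega)=0$ otherwise. Finally, let
$$\psi_k=\sum_{m\in\Z}\tau_k(m)\,v_k\circ S^m,\qquad\text{where }\tau_k(m)=\max\{0,\,1-2^{-k}|m|\}.$$
Among $2^{k+1}$ consecutive values of $m$, at most one can have $v_k(S^m\omega)\neq0$, and this value is determined by $z(\omega)$. Hence $\|\psi_k\circ S-\psi_k\|_\infty\leq2^{-k}$. So for $\alpha\in\T$ we get a continuous function $\varphi\colon\Omega\to\T$ by setting
$$\varphi=\alpha+\frac12\sum_{k\geq1}(\psi_k\circ S-\psi_k)\pmod 1.$$
Define a homeomorphism $f_x$ of $\Omega_x\times\T$ by
$$f_x(\omega,u)=(S\omega,\,u+\varphi(\omega)).$$

\begin{lemma}\label{ergodic}
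There is $\alpha$ for which all the systems $f_x$ are strictly ergodic and isomorphic to each other as measure-preserving systems.
\end{lemma}

\begin{proof}
We follow Furstenberg \cite{Fu}. The function $\varphi_0=\varphi\circ\iota_x$ on $X$ does not depend on $x$. Let $f_0$ be the skew product on $X\times\T$ defined by $S_0$ and $\varphi_0$. It preserves $\bar\mu=\mu\times\mathrm{Leb}$.

By Lemma \ref{morse}, $\mu$ is ergodic. If $\bar\mu$ is not ergodic, then Fourier expansion in the circle variable gives an integer $q\neq0$ and a measurable function $\phi$ of modulus one with $\phi\circ S_0=\exp(2\pi iq\varphi_0)\phi$. If the same $q$ occurs for two values $\alpha$ and $\alpha'$, then $\exp(2\pi iq(\alpha-\alpha'))$ is an eigenvalue of $(X,\mu,S_0)$. There are only countably many eigenvalues, so we can choose $\alpha$ for which $\bar\mu$ is ergodic.

Any $f_0$-invariant probability measure projects to $\mu$, so the average of its rotations in the circle variable is $\bar\mu$. These rotations are invariant and $\bar\mu$ is ergodic, so the measure equals $\bar\mu$.

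An $f_x$-invariant probability measure projects to the Haar measure of $\Z_2$. By Lemma \ref{fibres}(1), it is concentrated on $\iota_x(X)\times\T$. Hence it is the image of $\bar\mu$, which has full support in $\Omega_x\times\T$.
\end{proof}

Fix such an $\alpha$. The cocycle is designed so that $P_k$ can be read from asymptotic pairs.

\begin{lemma}\label{holonomy}
Let $k\geq1$ and $\omega,\omega'\in\Omega_x(k,\kappa)$. The points $(\omega,u)$ and $(\omega',u')$ are forward asymptotic under $f_x$ if and only if
$$u-u'=\tfrac12\big(p_k(\omega)-p_k(\omega')\big)\pmod1.$$
\end{lemma}

\begin{proof}
By Lemma \ref{fibres}(2), we have $\psi_l(S^m\omega)=\psi_l(S^m\omega')$ for all $m$ and all $l\neq k$, while
$$\psi_k(S^m\omega)-\psi_k(S^m\omega')=\tau_k(m)\big(p_k(\omega)-p_k(\omega')\big).$$
The sum of $\varphi(S^m\omega)-\varphi(S^m\omega')$ over $0\leq m<M$ therefore telescopes. After $M\geq2^k$ steps, the circle coordinates of the two points differ by $u-u'-\frac12(p_k(\omega)-p_k(\omega'))$.
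\end{proof}

\section{Isomorphism type of the circle extensions}\label{s:iso}

\begin{theorem}\label{forward}
If $x\,E\,x'$, then $f_x$ and $f_{x'}$ are conjugate.
\end{theorem}

\begin{proof}
Take $a$ as in Proposition \ref{normal}(2). Then $aR^x_j=R^{x'}_j$ for all $j\in J'$. Let $\gamma$ be given by Lemma \ref{finite}.

We claim that $\iota_{x'}\Lambda_\gamma\iota_x^{-1}$ extends continuously to $\Omega_x$. This map commutes with $S$, so it suffices to extend its coordinates at time $0$. For $z$ and $\kappa$ this is clear. Consider one binary coordinate of $h^{x'}_j\circ\Lambda_\gamma$. Outside any clopen neighbourhood of $\zeta_j$, it is a continuous function of $(z,\kappa)$. For $n=\nu(z-\zeta_j)$ large, it agrees with a binary coordinate of $h^x_j$, as we now check.
\begin{itemize}
\item Let $j=k$, and let the coordinate be indexed by a ball $\beta$. For large $n$ we have $\kappa_nt_k\in C_n$. So by Lemma \ref{finite}(1), $\gamma_n\kappa_nt_k\in\beta$ if and only if $\kappa_nt_k\in a^{-1}\beta$.
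\item Let $j\in J'$, and let the coordinate be indexed by a tuple $t$. For large $n$ we have $\gamma_n\kappa_nt_j=t$ if and only if $\kappa_nt_j=a^{-1}t$. Also, $t\in R^{x'}_j$ if and only if $a^{-1}t\in R^x_j$.
\end{itemize}
This proves the claim. The same argument applies to the inverse map, with $a^{-1}$ and $\gamma^{-1}$. We obtain a conjugacy $\Phi_0\colon(\Omega_x,S)\to(\Omega_{x'},S)$ preserving the coordinate $z$.

By Lemma \ref{finite}(2), $|v_k\circ\Phi_0-v_k|\leq k2^{-k}$ on $\iota_x(X)$, and hence on $\Omega_x$. At each point only one term of $\psi_k$ can be nonzero, and it is determined by $z$. So $|\psi_k\circ\Phi_0-\psi_k|\leq k2^{-k}$ as well. Therefore
$$\chi=\frac12\sum_{k\geq1}(\psi_k\circ\Phi_0-\psi_k)$$
is continuous on $\Omega_x$, and $\varphi\circ\Phi_0-\varphi=\chi\circ S-\chi$ modulo $1$. The map $(\omega,u)\mapsto(\Phi_0\omega,u+\chi(\omega))$ is a conjugacy from $f_x$ to $f_{x'}$.
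\end{proof}

\begin{theorem}\label{backward}
If $f_x$ is conjugate to $f_{x'}^{\,\epsilon}$, where $\epsilon=\pm1$, then $\epsilon=1$ and $x\,E\,x'$.
\end{theorem}

\begin{proof}
Let $\Phi$ be a conjugacy. It maps connected components to connected components, and these are the circles $\{\omega\}\times\T$. So it induces a homeomorphism $\Phi_0\colon\Omega_x\to\Omega_{x'}$ with $\Phi_0S=S^\epsilon\Phi_0$.

\smallskip
\noindent\textbf{Step 1. The odometer.} The function $z(\Phi_0\omega)-\epsilon z(\omega)$ is continuous and $S$-invariant. By minimality it is a constant $b$. By Lemma \ref{fibres}, there are distinct asymptotic points over each of $\zeta_1,\zeta_2,\zeta_3$, and there are none over $Z^\circ$. Put $\zeta_*=0$. Then for $k=1,2,3$ there is $j(k)\in J\cup\{*\}$ with $\epsilon\zeta_k+b\equiv\zeta_{j(k)}$ modulo $\Z$. Hence
$$\epsilon(\zeta_1-\zeta_k)\equiv\zeta_{j(1)}-\zeta_{j(k)}\pmod{\Z}\qquad(k=2,3).$$
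If $\epsilon=-1$, linear independence forces both $j(1)=2$ and $j(1)=3$, which is absurd. So $\epsilon=1$. Linear independence now gives $j(1)=1$, so $b\in\Z$. After composing $\Phi$ with a power of $f_{x'}$, we may assume that $b=0$.

\smallskip
\noindent\textbf{Step 2. The group $K$.} Fix $\xi\in X$. By Step 1 and Lemma \ref{fibres}(1), $\Phi_0\iota_x\xi=\iota_{x'}\Lambda_\gamma\xi$ for some $\gamma\in K$. The continuous maps $\Phi_0\iota_x$ and $\iota_{x'}\Lambda_\gamma$ agree on the dense orbit of $\xi$, so they are equal. It follows that $\kappa(\Phi_0\omega)=\gamma\kappa(\omega)$ for all $\omega\in\Omega_x$. Thus $\Phi_0$ maps $\Omega_x(j,1)$ onto $\Omega_{x'}(j,\gamma)$.

By Lemma \ref{fibres}(3), this gives a homeomorphism $\Theta_j\colon Y^x_j\to Y^{x'}_j$. Applying $\Phi_0\iota_x=\iota_{x'}\Lambda_\gamma$ to a sequence as in \eqref{approach} with $\kappa=1$, we get
\begin{equation}\label{theta}
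\Theta_j(\theta^x_j(t))=\lim_n\theta^{x'}_j(\gamma_nt)\qquad\text{for all }t\in C^{(r(j))}.
\end{equation}

\smallskip
\noindent\textbf{Step 3. The countable structure.} First let $j$ be the index of the relation $C$. Then $Y^x_j=Y^{x'}_j$ is the one-point compactification of $C$, and $\Theta_j$ permutes its isolated points. By \eqref{theta}, there is a permutation $a$ of $C$ such that, for each $c$, we have $\gamma_nc=ac$ for all large $n$. For every $j\in J$, formula \eqref{theta} now reads
\begin{equation}\label{theta2}
\Theta_j(\theta^x_j(t))=\theta^{x'}_j(at).
\end{equation}

Let $j\in J'$ index any of the other relations. The first entries of all tuples in $R^x_j$ lie in one tree, so the complement of $R^x_j$ is infinite. Thus $t\in R^x_j$ if and only if no other tuple has the same image as $t$ under $\theta^x_j$. The same holds for $x'$. Since $\Theta_j$ is injective, \eqref{theta2} gives $aR^x_j=R^{x'}_j$.

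In particular, $a$ preserves every $F$-orbit of injective tuples, which means that $a\in A$. Moreover, $aR_k(x)=R_k(x')$ for all $k$.

\smallskip
\noindent\textbf{Step 4. The roots.} Suppose that $|a|_k\geq2^k$ for infinitely many $k$. For such a $k$, pick $c\in C\setminus T_k$. Let $\omega_k$ and $\omega'_k$ be the points of $\Omega_x(k,1)$ at which $y_k$ equals $\theta^x_k(o_k)$ and $\theta^x_k(c)$, respectively. Then $p_k(\omega_k)=1$ and $p_k(\omega'_k)=0$. By Lemma \ref{holonomy}, the points
$$\eta_k=(\omega_k,\tfrac12),\qquad\eta'_k=(\omega'_k,0)$$
are forward asymptotic. So are their images under $\Phi$.

By \eqref{theta2}, $p_k(\Phi_0\omega_k)=P_k(ao_k)=0$ and $p_k(\Phi_0\omega'_k)=P_k(ac)=0$. By Lemma \ref{holonomy} again, $\Phi\eta_k$ and $\Phi\eta'_k$ have the same circle coordinate. So they differ only in the coordinate $y_k$ at time $0$, and their distance tends to $0$ as $k\to\infty$. But the circle coordinates of $\eta_k$ and $\eta'_k$ differ by $\frac12$. This contradicts the uniform continuity of $\Phi^{-1}$.

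Hence $|a|_k<2^k$ for all large $k$, and $x\,E\,x'$ by Proposition \ref{normal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{flip}]
It remains to transfer the systems to $2^\N\times\T$ in a Borel way. Identify $\Omega$ with a closed subset of $2^\N$. For each $\xi\in X$, the map $x\mapsto\iota_x\xi$ is continuous. The set $\Omega_x$ is the closure of the image under $\iota_x$ of a fixed countable dense subset of $X$, so $x\mapsto\Omega_x$ is Borel.

Let $e_x\colon2^\N\to\Omega_x$ be the homeomorphism that follows the splitting nodes of the tree of the perfect set $\Omega_x$. Both $e_x$ and its inverse are Borel jointly in $x$ and the argument. Put
$$\tilde f_x(\omega,u)=(e_x^{-1}Se_x\omega,\ u+\varphi(e_x\omega)).$$
The Borel structure of $\Homeo(2^\N\times\T)$ is generated by point evaluations, so $x\mapsto\tilde f_x$ is Borel. By Lemma \ref{ergodic}, the maps $\tilde f_x$ have the properties listed in Theorem \ref{main}. By Theorems \ref{forward} and \ref{backward}, the map $x\mapsto\tilde f_x$ reduces $E$ both to conjugacy and to flip conjugacy. Finally, $E$ is complete by Lemma \ref{source}.
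\end{proof}

\section{The unitary group}\label{s:unitary}

\begin{proof}[Proof of Theorem \ref{unitary}]
Let $G$ be any Polish group, and apply Theorem \ref{lift} with $O_k=G$. For $a\in A$ put
$$\|a\|=\sum_{k\geq1}2^{-k}|a|_k,\qquad\text{and let}\qquad H=\{a\in A:\|a\|<\infty\}.$$
Then $H$ is a subgroup of $B$ containing $F$, and $\pi(H)=G$ by Theorem \ref{lift}(1). If $\|a\|<2^{-k}$, then $a\in A_k$ and $|a|_j\leq2^j$ for all $j$. So $\|a\|=0$ only for $a=1$. Moreover, by Theorem \ref{lift}(3),
\begin{equation}\label{cont}
\|a_n\|\to0\quad\text{implies}\quad\pi(a_n)\to1.
\end{equation}

The path metric of a tree is a kernel conditionally of negative type. Hence so is the kernel
$$\|a^{-1}b\|=\sum_k2^{-k}d_k(ao_k,bo_k)$$
on $H$. By Schoenberg's theorem, $a\mapsto\exp(-\|a\|)$ is a function of positive type on the abstract group $H$. The GNS construction gives a unitary representation $\rho$ of $H$ with a cyclic unit vector $\eta$ such that
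$$\langle\rho(a)\eta,\eta\rangle=\exp(-\|a\|).$$
For these three facts see \cite[Appendix C]{BHV}. By Lemma \ref{retract} and dominated convergence, $\|a^{-1}r_n(a)\|\to0$ for every $a\in H$. Thus $\rho(F)\eta$ is dense in $\rho(H)\eta$, and the Hilbert space is separable. We may regard its unitary group as a closed subgroup of $U(\ell^2)$.

The representation $\rho$ is injective, and $\rho(a_n)\to1$ strongly implies $\|a_n\|\to0$. By \eqref{cont}, $\pi\rho^{-1}\colon\rho(H)\to G$ is a continuous surjective homomorphism. By Fact \ref{polish}, it extends to a continuous open homomorphism from the closure of $\rho(H)$ onto $G$.

Every Borel action of $G$ is therefore a Borel action of a closed subgroup of $U(\ell^2)$ with the same orbits. By the Mackey--Hjorth extension theorem \cite[Theorem 3.5.2]{Ga}, its orbit equivalence relation is Borel reducible to one induced by $U(\ell^2)$. Taking the action in Fact \ref{cube} gives the second assertion.
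\end{proof}

\section{Remarks and questions}

Theorem \ref{main} determines the least dimension in which minimal systems reach the maximal complexity, but it does not settle the problem on manifolds. Our symmetries come from a product of finite groups acting on a Cantor set, and the construction does not carry over to a connected phase space as it stands. Minimal homeomorphisms of the circle are classified by their rotation numbers. For the two-torus we have not improved the lower bound of \cite{Pe}.

\begin{question}
Is there a closed manifold on which conjugacy of minimal homeomorphisms is a complete orbit equivalence relation? Is $\T^2$ such a manifold?
\end{question}

For pointed systems the degree is known \cite{LP}, but we do not know whether it depends on the dimension.

\begin{question}
Is conjugacy of pointed minimal compact systems Borel reducible to its restriction to one-dimensional systems?
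\end{question}

\end{document}
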